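# Finite linearity defect of the residue field implies Koszulness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a commutative Noetherian local ring whose residue field has finite linearity defect is Koszul. This answers a question of Herzog and Iyengar from 2005. We also construct an absolutely Koszul algebra without the Backelin–Roos property, and we complete the classification of the absolutely Koszul Veronese rings in characteristic zero.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be a commutative Noetherian local ring, and let $F$ be the minimal free resolution of a finitely generated module $M$. The *linear part* $\operatorname{lin}F$ is the associated graded complex of the filtration $\mathcal F^wF_i=\mathfrak m^{w-i}F_i$. Herzog and Iyengar [HI] defined the *linearity defect*
$$\operatorname{ld}_RM=\sup\{i: H_i(\operatorname{lin}F)\ne0\}.$$
The ring $R$ is *Koszul* if $\operatorname{gr}_{\mathfrak m}R$ is a Koszul algebra, or equivalently if $\operatorname{ld}_Rk=0$. It is *absolutely Koszul* if $\operatorname{ld}_RM<\infty$ for every finitely generated $M$. The same definitions apply to graded modules over standard graded algebras.

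### The Herzog–Iyengar question

Herzog and Iyengar asked whether $\operatorname{ld}_Rk<\infty$ forces $R$ to be Koszul [HI, Question 1.14]. This is the analogue, for Koszul rings, of the Auslander–Buchsbaum–Serre theorem. A positive answer was known in the following cases:

* standard graded algebras [HI], by way of a theorem of Avramov and Peeva [AP];
* rings with $\mathfrak m^3=0$ (Şega [Se]) or $\mathfrak m^4=0$ (Ahangari Maleki [AM]);
* complete intersections and Cohen–Macaulay Golod rings (Şega [Se], Myers [My]);
* in residue characteristic zero, rings with $\mathfrak m^2$ principal and Cohen–Macaulay rings of almost minimal multiplicity (Kien and Nguyen [KN], 2025).

Our main result answers the question in general, in a sharper form.

**Theorem A.** *Let $(R,\mathfrak m,k)$ be any commutative Noetherian local ring, and let $F$ be the minimal free resolution of $k$. Let $n\ge0$ and $s\ge1$. If $H_i(\operatorname{lin}F)=0$ for $n<i\le n+s$, then $H_i(\operatorname{lin}F)=0$ for $0<i\le s$.*

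*In particular, if $\operatorname{ld}_Rk<\infty$, then $R$ is Koszul.*

It follows that every absolutely Koszul local ring is Koszul, which answers [CDR, Question 6.14]. Together with the local theorem of Ahangari Maleki and Şega [AMS], Theorem A also shows that when $\mathfrak m^2$ has at most three generators, $R$ is absolutely Koszul if and only if $\operatorname{ld}_Rk<\infty$.

### Absolutely Koszul algebras

A standard graded algebra has the *Backelin–Roos property* if it is the image of a graded complete intersection under a Golod homomorphism. Koszul algebras with this property are absolutely Koszul [HI, Theorem 5.9].

Conca, Iyengar, Nguyen and Römer [CINR, §1] raised the problem of whether the converse holds, at least after a field extension. It does when $\dim_kR_2\le3$ [AMS], and for algebras defined by at most four quadrics in characteristic zero [MM]. We show that it fails in general.

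**Theorem B.** *Over every field of characteristic different from $2$ there is a standard graded, Koszul, absolutely Koszul algebra $R$ with $R_3=0$ that does not have the Backelin–Roos property over any extension field.*

Let $V_{n,c}$, with $c\ge2$, be the $c$-th Veronese subring of $k[x_1,\dots,x_n]$. In characteristic zero, [CINR, §5] shows that $V_{n,c}$ is absolutely Koszul if
$$n\le3,\qquad\text{or}\qquad n=4\text{ and }c\le4,\qquad\text{or}\qquad n\le6\text{ and }c=2.\tag{$*$}$$
Using machine computations, Nguyen [Ng] found families of Veronese rings that are not absolutely Koszul, and classified the absolutely Koszul Segre products in characteristic zero. We treat all the Veronese rings outside $(*)$, by hand.

**Theorem C.**

1. *Over any field, $V_{n,c}$ is not absolutely Koszul unless $(*)$ holds. Thus in characteristic zero it is absolutely Koszul if and only if $(*)$ holds.*
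2. *Let $k$ be algebraically closed and let $e\le r\le e^2/4$. The algebra defined by a general space of quadrics of codimension $r$ in $e$ variables is not absolutely Koszul.*

Part (1) confirms the conjecture of [CINR] that no Veronese ring outside $(*)$ has the Backelin–Roos property. The bound $r\ge e$ in (2) is sharp. Indeed, the general algebra is Koszul for $r\le e^2/4$ [CTV], and it is absolutely Koszul for $r<e$ [Co, AIS].

### Methods

To prove Theorem A, we degenerate the minimal model of $R$ to a graded-commutative dg algebra $B$ such that $\operatorname{lin}F$ computes $\operatorname{Tor}^B(\operatorname{gr}R,k)$. If $\operatorname{ld}_Rk$ is finite, then $\operatorname{gr}R$ is a perfect $B$-module of Euler characteristic $1$. Taking traces then shows that $B\to\operatorname{gr}R$ is a quasi-isomorphism. The degeneration uses the word-length filtration familiar from rational homotopy theory. The trace argument is an algebraic form of the Becker–Gottlieb transfer [BG].

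Theorems B and C use square-zero matrices of linear forms. Their proofs are independent of Section 2.

## 2. Proof of Theorem A

Completion does not change $\operatorname{lin}F$. So we assume $R=Q/I$, where $(Q,\mathfrak n,k)$ is a complete regular local ring and $I\subseteq\mathfrak n^2$. Put $G=\operatorname{gr}_{\mathfrak m}R$.

In this section *degree* means homological degree, and *weight* means the grading that comes from a filtration. All filtrations are descending filtrations by subcomplexes. They are complete and separated in each degree, and $\mathcal F^wC=C$ for $w\le0$.

**Lemma 2.1.** *If $H_i(\operatorname{gr}^vC)=0$ for all $v\ge w$, then $H_i(\mathcal F^wC)=0$.*

*Proof.* For $v\ge w$, a cycle in $\mathcal F^vC_i$ is the sum of the boundary of an element of $\mathcal F^vC_{i+1}$ and a cycle in $\mathcal F^{v+1}C_i$. Iterate, and sum the resulting convergent series. ∎

### The dg algebra $B$

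Let $A=Q[X]\to R$ be a minimal model [Av, §7.2]. This is a surjective quasi-isomorphism of dg $Q$-algebras with the following properties:

* $X=\bigsqcup_{i\ge1}X_i$, where $X_i$ is a finite set of variables of degree $i$;
* $A$ is exterior on the odd variables and polynomial on the even ones;
* $\partial X\subseteq J^2$, where $J$ is the ideal generated by $\mathfrak n$ and $X$.

By the Leibniz rule, $\partial J^p\subseteq J^{p+1}$. Hence
$$\mathcal F^wA_i=(J^{w-i})_i$$
defines a multiplicative filtration by subcomplexes. It is complete and separated on each finite free $Q$-module $A_i$. Set
$$B=\operatorname{gr}A=k[X_0\sqcup X],$$
where $X_0$ is a basis of $\mathfrak n/\mathfrak n^2$. This is a graded-commutative dg algebra whose differential preserves weight. A variable in $X_i$ has degree $i$ and weight $i+1$. In particular, each weight component of $B$ is finite-dimensional, and the component of weight $0$ is $k$. The map $A\to R$ induces a surjection of dg algebras $B\to G$, with $G$ in degree $0$.

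We use the following standard facts about semifree modules; see [Av, §1]. If $M$ is semifree, then $\operatorname{Hom}(M,-)$ and $M\otimes-$ preserve quasi-isomorphisms. Since $B$ is connected with respect to weight, each of the modules $N=k$ and $N=G$ has a minimal weight-graded semifree resolution. Its underlying module is $B\otimes_k\operatorname{Tor}^B(k,N)$. Denote these resolutions by
$$\overline P=B\otimes_kV\longrightarrow k,\qquad M=B\otimes_kW\longrightarrow G.$$

**Lemma 2.2.** *The space $V_i=\operatorname{Tor}_i^B(k,k)$ is finite-dimensional and concentrated in weight $i$.*

*Proof.* Compute Tor by the reduced bar construction, which is finite-dimensional in each weight. Consider an element $[b_1|\cdots|b_p]$, where the $b_j\ne1$ are monomials of total degree $q$ involving $\ell$ variables altogether, counted with multiplicity. This element has degree $p+q$ and weight $\ell+q$.

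The differential has two parts. The part given by multiplication preserves $q$, and the part given by the differential of $B$ lowers $q$. Filtering by $q$ gives a convergent spectral sequence that starts from $\operatorname{Tor}^{B^\natural}(k,k)$, where $B^\natural$ is $B$ with zero differential.

The algebra $B^\natural$ is a tensor product of polynomial and exterior algebras in one variable. Over each of these, $k$ has a linear resolution. So the first page is concentrated where $\ell=p$, that is, where degree equals weight. ∎

**Proposition 2.3.** *There is an isomorphism of complexes of graded $G$-modules $\operatorname{lin}F\cong G\otimes_B\overline P$.*

*Proof.* Fix a homogeneous basis of $V$, and let $P$ be the free graded $A$-module on that basis. Filter it by
$$\mathcal F^wP=\bigoplus_v(\mathcal F^{w-|v|}A)\,v.$$
By Lemma 2.2, $\operatorname{gr}P=\overline P$ as bigraded $B$-modules. We lift the differential of $\overline P$ to $P$.

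Let $P^{(j)}$ and $\overline P^{(j)}$ be the submodules generated by the basis elements of degree at most $j$. Start with $P^{(0)}=A$. Suppose that $P^{(j)}$ is a filtered dg module with $\operatorname{gr}P^{(j)}=\overline P^{(j)}$, and let $v$ be a basis element of degree $j+1$. Its boundary in $\overline P$ is a cycle of $\overline P^{(j)}$ of degree $j$ and weight $j+1$. Lift this cycle to $z\in\mathcal F^{j+1}P^{(j)}_j$. Then $\partial z$ is a cycle in $\mathcal F^{j+2}P^{(j)}_{j-1}$.

The complexes $\overline P^{(j)}$ and $\overline P$ agree in degrees at most $j$. Hence $H_{j-1}(\overline P^{(j)})$ vanishes in all positive weights. By Lemma 2.1, $\partial z=\partial z'$ for some $z'\in\mathcal F^{j+2}P^{(j)}_j$. Define $\partial v=z-z'$ and extend by the Leibniz rule. This completes the induction.

By Lemma 2.1, $\mathcal F^1P$ is acyclic. So $P\to P/\mathcal F^1P=k$ is a semifree resolution over $A$. Since $A\to R$ is a quasi-isomorphism, so is $P\to R\otimes_AP$. Thus $R\otimes_AP$ is a resolution of $k$ by finite free $R$-modules.

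Let $v$ and $v'$ be basis elements of degrees $j+1$ and $j$. The coefficient of $v'$ in $\partial v$ lies in $\mathcal F^1A_0=\mathfrak n$. Its class in $\mathfrak n/\mathfrak n^2$ is the corresponding coefficient in $\overline P$. Therefore $R\otimes_AP$ is minimal, and its linear part is $G\otimes_B\overline P$. ∎

We now have $B_0$-linear quasi-isomorphisms
$$\operatorname{lin}F\cong G\otimes_B\overline P\longleftarrow M\otimes_B\overline P\longrightarrow M\otimes_Bk=W.$$
So $W_i\cong H_i(\operatorname{lin}F)$. This is a finitely generated $G$-module annihilated by $G_+$. Hence each $W_i$ is finite-dimensional.

### Euler characteristic and trace

**Lemma 2.4.** *If $W_{n+1}=0$ for some $n\ge0$, then $\sum_{i=0}^n(-1)^i\dim_kW_i=1$.*

*Proof.* Write $\chi(C)=\sum_{i=0}^n(-1)^i\operatorname{length}H_i(C)$, and put $C^w=F/\mathcal F^wF$. We have $C^0=0$ and exact sequences
$$0\to\operatorname{gr}^wF\to C^{w+1}\to C^w\to0.$$
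Since $H_{n+1}(\operatorname{gr}^wF)=0$ for all $w$, induction gives $H_{n+1}(C^w)=0$ for all $w$. The long exact sequences then give
$$\chi(C^w)=\sum_{v<w}\chi(\operatorname{gr}^vF).$$
Choose $w$ larger than every weight occurring in $W_{\le n}$. The right side is then the sum in the statement. By Lemma 2.1, $H_i(\mathcal F^wF)=0$ for $i\le n$. Hence $H_i(C^w)=H_i(F)$ for $i\le n$, and the left side is $1$. ∎

**Lemma 2.5.** *Let $M'=B\otimes_kW'$ be a dg $B$-module with $W'$ finite-dimensional, and let $z\in B$ be a cycle. If multiplication by $z$ on $M'$ is $B$-linearly null-homotopic, then $\big(\sum_i(-1)^i\dim_kW'_i\big)z$ is a boundary in $B$.*

*Proof.* Identify $\operatorname{End}_B(M')$ with the graded tensor product $B\otimes_k\operatorname{End}_k(W')$. Its differential is $\partial_B\otimes1+[\delta,-]$, where $\delta$ is the matrix of the differential of $M'$. Define the supertrace by
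$$\operatorname{str}(b\otimes T)=b\sum_i(-1)^i\operatorname{tr}(T_{ii}),$$
where $T_{ii}$ is the component of $T$ from $W'_i$ to $W'_i$.

Since $B$ is graded-commutative, $\operatorname{str}$ vanishes on graded commutators. It is therefore a chain map $\operatorname{End}_B(M')\to B$. Apply it to the boundary $z\cdot\mathrm{id}$. ∎

### Conclusion of the proof

Assume that $W_i=0$ for $n<i\le n+s$. Then $M'=B\otimes_kW_{\le n}$ is a dg submodule of $M$ of finite rank. It contains every element of $M$ of degree at most $n+s$.

Let $z\in B$ be a cycle of degree $j<s$ that maps to zero in $G$. By graded commutativity, $z\cdot\mathrm{id}$ is a cycle in $\operatorname{Hom}_B(M,M)$. It maps to zero under the quasi-isomorphism
$$\operatorname{Hom}_B(M,M)\to\operatorname{Hom}_B(M,G).$$
So it is the boundary of a $B$-linear map $h$ of degree $j+1\le s$. We have $h(W_{\le n})\subseteq M_{\le n+s}\subseteq M'$. Hence $h$ restricts to a null-homotopy of $z$ on $M'$. By Lemmas 2.4 and 2.5, $z$ is a boundary in $B$.

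Thus $H_j(B)\to H_j(G)$ is injective for $j<s$. Let $K=\ker(B\to G)$. Since $G$ lies in degree $0$, we get $H_j(K)=0$ for $j<s$.

The complex $K\otimes_B\overline P$ has an increasing exhaustive filtration with quotients $K\otimes_kV_i$ for $i\ge0$. So its homology also vanishes in degrees less than $s$. The exact sequence
$$0\to K\otimes_B\overline P\to\overline P\to\operatorname{lin}F\to0$$
now gives $H_i(\operatorname{lin}F)=0$ for $0<i\le s$.

Finally, if $\operatorname{ld}_Rk=n<\infty$, the hypothesis holds for every $s$. Hence $\operatorname{ld}_Rk=0$. ∎

**Remark.** Commutativity is essential. The enveloping algebra of the Heisenberg Lie algebra has two generators of degree one and two cubic relations. It has finite global dimension, so its residue field has finite linearity defect, but it is not Koszul.

## 3. Proof of Theorem B

From now on $R$ is a standard graded $k$-algebra. A *square-zero matrix* over $R$ is a $d\times d$ matrix $\Phi$, with $d\ge1$, whose entries lie in $R_1$ and which satisfies $\Phi^2=0$. Write $H^j(\Phi)$ for the cohomology at $R_j^d$ of the complex
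$$0\to R_0^d\xrightarrow{\Phi}R_1^d\xrightarrow{\Phi}R_2^d\to\cdots.$$

For a quadric $f=\sum_{i\le j}f_{ij}y_iy_j$ in $e$ variables, the *Clifford algebra* $C_f$ has generators $\xi_1,\dots,\xi_e$ and relations
$$\xi_i^2=f_{ii},\qquad \xi_i\xi_j+\xi_j\xi_i=f_{ij}\quad(i<j).$$
Thus $(\sum y_i\xi_i)^2=f$. The $2^e$ ordered squarefree monomials in the $\xi_i$ form a basis of $C_f$. The structure constants are polynomials in the coefficients of $f$.

### A criterion for absolute Koszulness

For $d=1$, the next result is the theorem on Conca generators in [AIS]. The proof is a coherence argument in the spirit of Backelin and Roos [BR].

**Proposition 3.1.** *Suppose that $R_3=0$ and that $R$ has a square-zero matrix $\Phi$ with $H^2(\Phi)=0$. Then $R$ is Koszul and absolutely Koszul.*

*Proof.* Let $b,b'$ range over a basis of $R_1$. Embed $R_2^*$ in $R_1^*\otimes R_1^*$ by dualizing multiplication, and put $U=T(R_1^*)/(R_2^*)$. The minimal resolution $Y$ of the left $U$-module $k$ begins
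$$U\otimes R_2^*\xrightarrow{\psi}U\otimes R_1^*\to U,\qquad \psi(a\otimes\zeta)=\sum_{b,b'}\zeta(bb')\,ab^*\otimes b'^*.\tag{1}$$

Write $\Phi=\sum_bb\,\rho_b$ with $\rho_b\in M_d(k)$. Since $\Phi^2=0$, the space $L=k[t]^d$ of row vectors is a graded right $U$-module on which $b^*$ acts as $t\rho_b$.

The map $L\otimes_U\psi$ is $t$ times the transpose of the surjection $\Phi:R_1^d\to R_2^d$, so it is injective. Hence $\operatorname{Tor}_2^U(L,k)=0$, and therefore $\operatorname{pd}_UL\le1$. It follows that $L\otimes_UY_4\to L\otimes_UY_3$ is surjective. Since $Y$ is minimal, comparing lowest degrees gives $Y_3=0$.

Thus $U$ is Koszul of global dimension at most $2$. Its Koszul dual vanishes in degrees at least $3$ and agrees with $R$ in lower degrees, so it equals $R$. Hence $R$ is Koszul and $\operatorname{Ext}_R(k,k)\cong U$.

Next, let $0\to Z_2\to Z_1\to Z_0$ be the minimal resolution of a finitely presented graded left $U$-module. Since $\operatorname{pd}_UL\le1$, the $k[t]$-linear map $L\otimes_UZ_2\to L\otimes_UZ_1$ is injective. So $\operatorname{rank}Z_2\le\operatorname{rank}Z_1<\infty$. Consequently, the kernel and cokernel of any map between finite graded free $U$-modules have finite resolutions by finite free modules.

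We now use the formula
$$\operatorname{ld}_RM=\operatorname{reg}_U\operatorname{Ext}_R(M,k),$$
valid over a Koszul algebra, where Ext is graded by cohomological degree [HI, §5; Ya, Theorem 3.9]. It holds because the graded dual of the linear part of the resolution of $M$ is the Koszul complex that computes $\operatorname{Tor}^U(k,\operatorname{Ext}_R(M,k))$.

To prove that $\operatorname{ld}_RM<\infty$, we may replace $M$ by its first syzygy. Then $\mathfrak m^2M=0$, where $\mathfrak m=R_+$. The sequence
$$0\to\mathfrak mM\to M\to M/\mathfrak mM\to0$$
exhibits $\operatorname{Ext}_R(M,k)$ as an extension, up to shifts, of the kernel and cokernel of a map between finite free $U$-modules. So it has a finite resolution by finite free modules, and its regularity is finite. ∎

### The example

The example uses a matrix identity that holds in size two but fails in size three. Assume $\operatorname{char}k\ne2$, and put
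$$p(u,v)=\big[[u,v]^2,\,u\big]\in k\langle u,v\rangle.$$
This polynomial vanishes on $2\times2$ matrices, since the square of a traceless $2\times2$ matrix is scalar. This is the Wagner–Hall identity.

On the other hand, let $u_0=\operatorname{diag}(0,1,-1)$ and let $v_0$ be the matrix of a $3$-cycle. Then $[u_0,v_0]=Dv_0$ and $p(u_0,v_0)=D'v_0^2$ for invertible diagonal matrices $D$ and $D'$. So $p(u_0,v_0)$ is invertible.

We apply Higman's linearization [Hi]. Elementary row and column operations transform
$$\begin{pmatrix}a+bc&0\\0&1\end{pmatrix}\quad\text{into}\quad\begin{pmatrix}a&b\\-c&1\end{pmatrix}.$$
Repeating this step, we obtain an integer $N$ and matrices $\Lambda_0,\Lambda_1,\Lambda_2\in M_N(k)$ such that
$$\Lambda_0+\Lambda_1u+\Lambda_2v\ \text{ is equivalent over $k\langle u,v\rangle$ to }\ \operatorname{diag}(p,p,p,p,1,\dots,1).\tag{2}$$
Here equivalence means multiplication on both sides by invertible matrices.

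Define a commutative algebra $R=k\oplus R_1\oplus R_2$ as follows. The space $R_1$ has basis $x_0,x_1,x_2,y_1,\dots,y_N$, the space $R_2$ has basis $z_1,\dots,z_N$, and
$$x_ax_{a'}=0,\qquad y_jy_{j'}=0,\qquad x_ay_j=\sum_i(\Lambda_a)_{ij}z_i.$$

The $3\times3$ matrix $\Phi=x_0I+x_1u_0+x_2v_0$ has square zero. The map $\langle y_1,\dots,y_N\rangle^{\oplus3}\to R_2^{\oplus3}$ that it induces has block matrix
$$\Lambda_0\otimes I+\Lambda_1\otimes u_0+\Lambda_2\otimes v_0.$$
By (2), this matrix is invertible. Hence $R$ is generated in degree one and $H^2(\Phi)=0$. By Proposition 3.1, $R$ is Koszul and absolutely Koszul.

**Lemma 3.2.** *Let $C$ be a Clifford algebra over an algebraically closed extension $K$ of $k$, and let $\xi_0,\xi_1,\xi_2$ be three of its standard generators. Right multiplication by $\Lambda(\xi)=\sum_a\Lambda_a\xi_a$ on $C^N$ has kernel of dimension at least $4\dim_KC$.*

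*Proof.* The algebra $C$ is a free right module over the Clifford subalgebra generated by $\xi_0,\xi_1,\xi_2$. So we may assume $C=C_f$ for a ternary quadric $f$. By semicontinuity of rank, we may take $f$ general.

Then $\xi_0$ is invertible, and the even part of $C$ is isomorphic to $M_2(K)$. The elements $u=\xi_0^{-1}\xi_1$ and $v=\xi_0^{-1}\xi_2$ lie in the even part, so $p(u,v)=0$. Since $\Lambda(\xi)=\xi_0(\Lambda_0+\Lambda_1u+\Lambda_2v)$, the claim follows from (2). ∎

### Failure of the Backelin–Roos property

The construction commutes with field extension, so it suffices to argue over $k$. Suppose that $P\to R$ is a surjective Golod homomorphism from a graded complete intersection. Then $P_1=R_1$. Since $R$ is Koszul, [HI, Proposition 5.8] (see also [CINR, Remark 3.1]) shows that $P$ is Koszul and that
$$\operatorname{Tor}_i^P(R,k)_j=0\quad\text{for }j>i+1.\tag{3}$$

In particular, $P$ is defined by a regular sequence of quadrics $f_1,\dots,f_c$. Its Koszul dual $E$ is the Clifford algebra of $\sum\chi_if_i$ over the polynomial ring $k[\chi_1,\dots,\chi_c]$; see [Sj] or [PP, Chapter 2].

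The minimal resolution of $k$ over $P$ is $P\otimes E^*$. So the graded dual of $\operatorname{Tor}^P(R,k)$ is the homology of
$$0\to E\otimes R_2^*\xrightarrow{\psi}E\otimes R_1^*\to E\to0,$$
where $\psi$ is given by the formula in (1). By (3), $\psi$ is injective.

Let $K$ be an algebraic closure of $k(\chi_1,\dots,\chi_c)$, and put $C=E\otimes_{k[\chi]}K$. By flatness, $\psi$ induces an injection
$$C^N\longrightarrow C^N\oplus C^3.$$
The two summands correspond to the $y_j^*$ and the $x_a^*$. The first component is right multiplication by $\Lambda(\xi)$, where $\xi_a=x_a^*$. Its kernel therefore embeds in $C^3$. This contradicts Lemma 3.2 and proves Theorem B. ∎

## 4. Proof of Theorem C

Absolute Koszulness is unaffected by algebraic field extensions, and it passes to algebra retracts [CINR, Lemma 2.2 and Proposition 2.3]. So we assume that $k$ is algebraically closed.

Write the Hilbert series of $R$ as $H_R(t)=h_R(t)/(1-t)^{\dim R}$. Call a square-zero matrix $\Phi$ *rigid* if $H^0(\Phi)=H^1(\Phi)=0$.

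**Lemma 4.1.** *If $\Phi$ is rigid and $h_R(-1)\ne0$, then $M=\operatorname{coker}\big(\Phi:R(-1)^d\to R^d\big)$ has infinite linearity defect.*

*Proof.* Let $F$ be the minimal graded resolution of $M$. Let $T$ be its linear strand, so that $T_i\subseteq F_i$ is generated by the elements of internal degree $i$. The complex $T$ is a direct summand of $\operatorname{lin}F$.

Since $H^0(\Phi)=0$, the map $T_1\to T_0$ is $\Phi$. For $i\ge1$, the space of generators of $T_{i+1}$ maps isomorphically onto the kernel of $(T_i)_{i+1}\to(T_{i-1})_{i+1}$. By rigidity and induction, $T_i=R(-i)^d$ for all $i$, and every differential is $\Phi$.

Suppose that $\operatorname{ld}_RM<\infty$. Then $T$ is exact in large degrees, so by periodicity it resolves $M$. This gives $H_M(t)=dH_R(t)/(1+t)$, which has a pole at $t=-1$. That is impossible for a finitely generated graded module. ∎

Let $S=k[y_1,\dots,y_e]$, and let $W_0\subseteq S_2$ be spanned by monomials. Its *graph* has the variables as vertices, with distinct $y_i$ and $y_j$ adjacent when $y_iy_j\notin W_0$. Call $W_0$ *admissible* if there is a nonempty set $D$ of variables such that:

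* $y^2\in W_0$ for all $y\in D$;
* the subgraph induced on $D$ is connected;
* every variable outside $D$ is adjacent to a variable in $D$.

The use of connectivity in the next lemma is modelled on the finiteness arguments for right-angled Artin groups in [BB].

**Lemma 4.2.** *Let $W_0$ be admissible. It has a $GL_e$-stable open neighbourhood in the Grassmannian of subspaces of $S_2$ such that $S/(W)$ has a rigid matrix for every $W$ in this neighbourhood.*

*Proof.* For $f\in W$, left multiplication by $\sum y_i\xi_i$ on $C_f$ defines a square-zero matrix $\Phi_f$ over $S/(W)$. On the total space of the tautological bundle $\{(W,f):f\in W\}$, the maps
$$0\to C_f\to S_1\otimes C_f\to(S_2/W)\otimes C_f$$
form a complex of vector bundles. So rigidity of $\Phi_f$ is an open condition on $(W,f)$. The bundle projection is open, and the existence of a rigid matrix is invariant under $GL_e$. It therefore suffices to find $f\in W_0$ with $\Phi_f$ rigid.

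Take $f=\sum_{y_i\in D}y_i^2$. Then $\xi_i$ is invertible for $y_i\in D$, so $H^0(\Phi_f)=0$.

Let $\sum y_i\otimes s_i$ be a cocycle. Then $\xi_is_j+\xi_js_i=0$ whenever $y_i$ and $y_j$ are adjacent. After subtracting a coboundary, we may assume that $s_i=0$ for one $y_i\in D$. Whenever $y_i\in D$ and $s_i=0$, the relation gives $s_j=0$ for every neighbour $y_j$. By admissibility, all the $s_j$ vanish. Hence $H^1(\Phi_f)=0$. ∎

### General spaces of quadrics

Let $e\le r\le e^2/4$, and choose a connected bipartite graph with $e$ vertices and $r$ edges. Let $W_0$ be spanned by the squares and by the monomials corresponding to non-edges. Then $W_0$ has codimension $r$, and it is admissible with $D$ the set of all variables. Also $(S/(W_0))_3=0$, since the graph has no triangles.

For general $W$, the algebra $R=S/(W)$ therefore has $R_3=0$ and a rigid matrix. Moreover $h_R(-1)=1-e+r>0$. Lemma 4.1 proves part (2).

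### Veronese rings

For $n'\le n$, the ring $V_{n',c}$ is a retract of $V_{n,c}$. So it suffices to treat $(n,c)=(7,2),(5,3),(5,4)$, and $(4,c)$ with $c\ge5$.

The coefficient $h_i$ of the $h$-polynomial is the coefficient of $t^{ic}$ in $(1+t+\dots+t^{c-1})^n$. In the first three cases the $h$-vectors are
$$(1,21,35,7),\qquad(1,30,45,5),\qquad(1,65,155,35),$$
so $h(-1)=8,\ 11,\ 56$ respectively. For $n=4$ we have $h_1=\binom{c+3}3-4$, $h_3=\binom{c-1}3$ and $h(1)=c^3$. Hence
$$h(-1)=\tfrac13(c-4)(c^2+4c-6)\ne0\quad\text{for }c\ge5.$$

Write $V_{n,c}=S/(W)$, where $S$ has one variable $y_m$ for each monomial $m$ of degree $c$, and $W$ is the space of quadratic relations. The initial space $W_0$ of $W$ for any term order lies in the closure of the $GL$-orbit of $W$. By Lemmas 4.1 and 4.2, it suffices to find an order for which $W_0$ is admissible.

Put $a=\lceil c/2\rceil$, $b=\lfloor c/2\rfloor$, $\alpha=x_1^ax_2^b$ and $\beta=x_3^ax_4^b$. List the monomials of degree $c$ in the order
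$$x_1^c,\ \dots,\ x_n^c,\ \alpha,\ \beta,\ \gamma,\ \delta,\ \text{all the others}.$$
The monomials $\gamma$ and $\delta$ are specified below, and $\delta$ is omitted when $c$ is even. Use the reverse lexicographic order in which earlier variables are smaller. We identify $m$ with $y_m$, and we take $D=\{\alpha,\beta,\gamma,\delta\}$.

Among the factorizations of a monomial of degree $2c$, the only one outside $W_0$ is the one that uses the earliest possible factor. So, if $m'$ equals $m$ or comes after it,
$$y_my_{m'}\notin W_0\iff mm'\text{ is divisible by no monomial listed before }m.\tag{4}$$

By (4), each pure power is adjacent to $\alpha$, the monomials $\alpha$ and $\beta$ are adjacent, and $y_\alpha^2,y_\beta^2\in W_0$. A later monomial $m$ is adjacent to neither $\alpha$ nor $\beta$ exactly when
$$(x_1^b\mid m\ \text{ or }\ x_2^a\mid m)\quad\text{and}\quad(x_3^b\mid m\ \text{ or }\ x_4^a\mid m).$$
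Call such monomials *exceptional*.

In each case below, $\gamma$ and $\delta$ are not exceptional, so $D$ is connected. Their squares are divisible by a pure power or by $\alpha$, so $y_\gamma^2,y_\delta^2\in W_0$. It remains to join each exceptional monomial to $\gamma$ or $\delta$.

**Case $c=2b$.** The exceptional monomials are $m=x_i^bx_j^b$ with $i\in\{1,2\}$ and $j\in\{3,4\}$. Take
$$\gamma=x_5x_6\ \text{ if }c=2,\qquad \gamma=x_1^{b-1}x_2^{b-1}x_3x_4\ \text{ if }c\ge4.$$
In $\gamma m$ every exponent is less than $c$. One of $x_1,x_2$ has exponent less than $b$, and so does one of $x_3,x_4$. By (4), $m$ is adjacent to $\gamma$.

**Case $c=2b+1\ge5$ and $n=4$.** Take $\gamma=x_1x_4^{2b}$ and $\delta=x_2^{2b}x_3$. There are six exceptional monomials.

| $m$ | neighbour | exponents of the product |
|---|---|---|
| $x_1^{b+1}x_3^b$ | $\gamma$ | $(b+2,\,0,\,b,\,2b)$ |
| $x_1^bx_2x_3^b$ | $\gamma$ | $(b+1,\,1,\,b,\,2b)$ |
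| $x_2^{b+1}x_3^b$ | $\gamma$ | $(1,\,b+1,\,b,\,2b)$ |
| $x_1^bx_3^{b+1}$ | $\delta$ | $(b,\,2b,\,b+2,\,0)$ |
| $x_1^bx_3^bx_4$ | $\delta$ | $(b,\,2b,\,b+1,\,1)$ |
| $x_1^bx_4^{b+1}$ | $\delta$ | $(b,\,2b,\,1,\,b+1)$ |

**Case $c=3$ and $n=5$.** Take $\gamma=x_4x_5^2$ and $\delta=x_2^2x_5$. There are seven exceptional monomials.

| $m$ | neighbour | exponents of the product |
|---|---|---|
| $x_1^2x_3$ | $\gamma$ | $(2,0,1,1,2)$ |
| $x_1x_2x_3$ | $\gamma$ | $(1,1,1,1,2)$ |
| $x_1x_3x_4$ | $\gamma$ | $(1,0,1,2,2)$ |
| $x_2^2x_3$ | $\gamma$ | $(0,2,1,1,2)$ |
| $x_1x_3^2$ | $\delta$ | $(1,2,2,0,1)$ |
| $x_1x_3x_5$ | $\delta$ | $(1,2,1,0,2)$ |
| $x_1x_4^2$ | $\delta$ | $(1,2,0,2,1)$ |

In both tables, no product is divisible by a pure power $x_i^c$, by $\alpha$ or by $\beta$. No product with $\delta$ is divisible by $\gamma$. So (4) gives the stated adjacencies. Thus $W_0$ is admissible in every case, which proves Theorem C. ∎
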